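\documentclass[11pt]{article}
\usepackage[hmargin=0.9in,vmargin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,mathtools,amsthm,amssymb,booktabs,xspace,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{claimproof}{\begin{proof}[Proof of Claim]}{\end{proof}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\MIS}{\textsc{MIS}\xspace}
\newcommand{\MWIS}{\textsc{MWIS}\xspace}
\newcommand{\LCol}{\textsc{List 3-Coloring}\xspace}

\title{An infinite hierarchy of intermediate complexities\\ in classes with a forbidden induced minor}
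\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bonnet and Chang recently showed that \textsc{Max Independent Set} can be NP-hard in $H$-induced-minor-free graphs even if $H$ is planar. This raised the problem of classifying its complexity for every $H$.

We show that, assuming the Exponential Time Hypothesis, there is no dichotomy between tractable and NP-hard cases, and not even a classification into finitely many levels of complexity. For every fixed $k\ge 35$, the time needed to solve the problem in $n$-vertex graphs that exclude the $3\times k$ grid as an induced minor is
\[2^{2^{(\log n)^{1-\Theta(1/k)}}}.\]
Thus each of these problems is neither solvable in quasipolynomial time nor NP-hard, and infinitely many of them are pairwise inequivalent under polynomial-time reductions. The same holds for \textsc{List 3-Coloring}.

Both bounds come from one extremal problem on words.
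\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
Many hard graph problems become easy when the input avoids a fixed pattern $H$. The usual goal is then a \emph{dichotomy}: efficient algorithms for some patterns, and NP-hardness for all the others. For \textsc{Max Independent Set} (\MIS) and its weighted variant \MWIS, such a dichotomy is known when $H$ is excluded as a minor, where the easy cases are exactly the planar graphs $H$. It is also known when $H$ is excluded as an induced subgraph, provided that quasipolynomial time counts as efficient~\cite{claws}.

For induced minors, planarity was expected to play the same role as for minors. Dallard, Milani\v{c}, and \v{S}torgel~\cite{DMS} asked whether excluding a planar induced minor makes \MWIS polynomial-time solvable. Gartland and Lokshtanov~\cite{Gartland} conjectured this for a family of problems that also includes \LCol. Bonnet and Chang~\cite{BC} refuted the conjecture and asked for a dichotomy instead. Mitsou, Rzążewski, and Stamoulis~\cite{MRS}, whose work is our starting point, also single out this classification as an open problem. It has three parts.
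\begin{enumerate}[(Q1)]
\item For which $H$ is \MIS solvable in (quasi)polynomial time in $H$-induced-minor-free graphs?
\item For which $H$ is it NP-hard?
\item Does every $H$ fall into one of these two cases?
\end{enumerate}

Concerning (Q1), polynomial algorithms are known for $P_6$~\cite{P6} and for several graphs whose exclusion leads to well-structured tree decompositions~\cite{DMS,MRS}. Quasipolynomial algorithms are known for paths and cycles~\cite{GL,PPR,cycles}.

Concerning (Q2), the problem is NP-hard for every non-planar $H$, for the $5\times5$ grid~\cite{BC}, and even for some trees on 16 vertices, as shown by Czyżewska, Masa\v{r}\'ik, Pilipczuk, and Rzążewski~\cite{CMPR}. Both papers also obtain hardness of \textsc{3-Coloring} for some planar $H$.

The work closest to (Q3) is due to Chudnovsky, Codsi, E~S, and Lokshtanov~\cite{CCEL}. They solve \MWIS in time $2^{2^{\Oh((\log n)^{1-\eps})}}$ in graphs that exclude both a wall and a biclique as induced minors, by bounding tree-independence number. Their theorem does not apply to the classes studied here, which contain all bicliques.

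\subsection*{Our results.}
We answer (Q3) in the negative, assuming the Exponential Time Hypothesis (ETH); see Table~\ref{tab}.

\begin{table}[t]
\centering
\begin{tabular}{l|l|l}
\toprule
Excluded induced minor & Complexity of \MIS & Source\\ \midrule
$P_6$, $K_{2,q}$, $W_4$, $K_5^-$, $\widehat K_4$, a windmill & polynomial & \cite{P6,DMS,windmill,MRS}\\
a path or a cycle & quasipolynomial & \cite{GL,PPR,cycles}\\
the $3\times k$ grid, $k\ge35$ & $2^{2^{(\log n)^{1-\Theta(1/k)}}}$ under ETH & Theorem~\ref{thm:main}\\
the $5\times5$ grid, some trees & NP-hard & \cite{BC,CMPR}\\
\bottomrule
\end{tabular}
\caption{Selected cases of \MIS in $H$-induced-minor-free graphs.}\label{tab}
\end{table}

\paragraph{Excluding a thin grid.}
Let $\cG_k$ be the class of graphs that exclude the $3\times k$ grid as an induced minor. For $0<\eps<1$ we write
\[E_\eps(n)=2^{2^{(\log n)^{1-\eps}}}.\]
This function grows faster than every quasipolynomial, but it is $2^{n^{o(1)}}$.

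\begin{theorem}\label{thm:main}
For every fixed $k\ge35$, the following hold for $n$-vertex graphs from $\cG_k$.
\begin{enumerate}[(1.)]
\item \MWIS and \LCol can be solved in time $\Oh(E_{1/(4k)}(n))$.
\item Assuming ETH, neither \MIS nor \LCol can be solved in time $\Oh(E_{23/k}(n))$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:hierarchy}
Assume ETH, let $k\ge35$, and let $\Pi$ be one of \MIS, \MWIS, and \LCol.
\begin{enumerate}[(1.)]
\item The problem $\Pi$ on $\cG_k$ is neither solvable in quasipolynomial time nor NP-hard.
\item There is no polynomial-time Turing reduction from $\Pi$ on $\cG_{100k}$ to $\Pi$ on $\cG_k$.
\end{enumerate}
\end{corollary}

As $\cG_k\subseteq\cG_{100k}$, we get an infinite, strictly increasing chain of problems between the polynomial and the NP-hard ones. Ladner~\cite{Ladner} constructed such chains by diagonalization. Here one arises from a classic problem by excluding a single planar graph.

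\paragraph{Other excluded graphs.}
Let $\Gamma_{m,k}$ be the grid with $m$ rows and $k$ columns. The \emph{Pohoata--Davies graph} $D_{m,k}$ consists of $m$ disjoint $k$-vertex paths and $k$ further vertices, the $i$-th of which is adjacent to the $i$-th vertex of every path. In particular, $D_{2,k}$ is $\Gamma_{3,k}$ without the edges of its middle row. Theorem~\ref{thm:main} follows from two more general statements.

\begin{theorem}\label{thm:lower}
Fix $j\ge1$ and let $k=10j+25$. In time $2^{\Oh((\log N)^{1+1/j})}$, an $N$-variable instance of \textsc{3-Sat} can be reduced to an instance of \MIS, or of \LCol, whose graph excludes both $\Gamma_{3,k}$ and $D_{2,k}$ as induced minors.
\end{theorem}

\begin{theorem}\label{thm:upper}
Fix $m\ge3$ and $k\ge4$. In $n$-vertex graphs that exclude both $\Gamma_{m,k}$ and $D_{m,k}$ as induced minors, \MWIS and \LCol can be solved in time $\Oh(E_{1/(4k)}(n))$.
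\end{theorem}

\begin{corollary}\label{cor:others}
Let $H$ be a planar graph that is an induced minor of a Pohoata--Davies graph and contains $D_{2,35}$ as an induced minor. Assuming ETH, \MIS and \LCol in $H$-induced-minor-free graphs are neither solvable in quasipolynomial time nor NP-hard.
\end{corollary}

For example, $H$ can be $D_{2,35}$ itself, which is subcubic and series-parallel.

\paragraph{Words with no long chain.}
The exponent in Theorem~\ref{thm:main} has a combinatorial origin. A word has a \emph{$p$-chain} if some contiguous part of it, restricted to some $p$ distinct letters, reads $a_1\cdots a_1\,a_2\cdots a_2\cdots a_p\cdots a_p$. Let $f_p(n)$ be the largest number of distinct letters in a word of length at most $n$ with no $p$-chain. For every fixed odd $p\ge5$, Lemmas~\ref{lem:few} and~\ref{lem:walks} give
\[\Omega\big((\log n)^{1-2/(p-1)}\big)\ \le\ \log f_p(n)\ \le\ 6(\log n)^{1-1/(p-1)}.\]
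The hard instances of Bonnet and Chang consist of rows that run straight through a sequence of columns. We make the rows move back and forth, following a word with no long chain, and this destroys all long $3\times k$ grids. In the other direction, we show that if a simple branching algorithm is slow, then the graph contains many paths that spell words with too many letters.

\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects notation and known results, and Section~\ref{sec:words} treats words. We prove Theorem~\ref{thm:lower} in Section~\ref{sec:hard}. Section~\ref{sec:structure} provides two structural lemmas, which are used in Section~\ref{sec:branching} to prove Theorem~\ref{thm:upper}. The remaining statements are derived in Section~\ref{sec:consequences}, and Section~\ref{sec:outro} lists open problems.

\section{Definitions and basic tools}\label{sec:prelim}
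We write $[n]=\{1,\dots,n\}$, and $\log$ has base 2. Arithmetic operations on weights take unit time. When a problem is restricted to a class, the input is promised to belong to that class. From ETH~\cite{IP} we only need that $N$-variable \textsc{3-Sat} cannot be solved in time $2^{N^{o(1)}}$. Formulas have no repeated clauses, so they have $\Oh(N^3)$ clauses, and no clause mentions a variable twice.

\paragraph{Graph theory.}
Two vertex sets \emph{touch} if they intersect or are joined by an edge. Otherwise they are \emph{anticomplete}. We apply these terms also to vertices, edges, and paths. By $B_G(v,r)$ we denote the \emph{ball} consisting of the vertices at distance at most $r$ from $v$ in $G$.

\paragraph{Induced minors.}
An \emph{induced minor model} of $H$ in $G$ assigns disjoint, nonempty, connected \emph{branch sets} to the vertices of $H$, so that two branch sets touch exactly when the corresponding vertices are adjacent.

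\begin{observation}\label{obs:model}
Let $G$ be $H$-induced-minor-free and let $F$ be a graph. Suppose that $G$ contains pairwise anticomplete connected sets $Y_a$ for $a\in V(F)$, and pairwise anticomplete connected sets $Y_e$ for $e\in E(F)$, such that $Y_e$ touches $Y_a$ if and only if $a\in e$. Then $F$ is $H$-minor-free.
\end{observation}
\begin{proof}
For $e=ab$, take a shortest $Y_a$-$Y_b$-path in $G[Y_a\cup Y_e\cup Y_b]$. Its interior is nonempty and lies in $Y_e$. These interiors and the sets $Y_a$ form an induced minor model of the graph obtained from $F$ by subdividing each edge once. Every minor of $F$ is an induced minor of that graph.
\end{proof}

\paragraph{Treewidth.}
We use two standard facts. For fixed $H$, every $H$-minor-free graph $F$ has $\Oh(|V(F)|)$ edges. A vertex-weighted graph of treewidth $t$ has a set of at most $t+1$ vertices whose removal leaves components of at most half of the total weight. We also need the following two theorems; the first is a form of the polynomial grid minor theorem.

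\begin{theorem}[Chekuri, Chuzhoy~\cite{CC}]\label{thm:CC}
There is $c>0$ such that every graph of treewidth $t$ has a subgraph of maximum degree at most 3 and treewidth $\Omega(t^c)$.
\end{theorem}

\begin{theorem}[Korhonen~\cite{Korhonen}]\label{thm:Kor}
For every fixed grid $H$, the $H$-induced-minor-free graphs of maximum degree $\Delta$ have treewidth $2^{\Oh(\Delta^5)}$.
\end{theorem}

\paragraph{Words.}
For a word $w$, let $|w|$ be its length, $\alpha(w)$ its number of distinct letters, and $\bar w$ its reversal. A \emph{factor} is a contiguous part of a word. The \emph{restriction} to a set of letters is obtained by erasing all other letters. Distinct letters $a_1,\dots,a_p$ are \emph{sorted} in a word if all of them occur and, for each $i<p$, every occurrence of $a_i$ precedes every occurrence of $a_{i+1}$. Thus a $p$-chain of $w$ is a sequence of $p$ letters sorted in some factor of $w$.

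\section{Words with no long chain}\label{sec:words}
\subsection{... have few letters}

\begin{lemma}\label{lem:few}
Let $p\ge3$. If $w$ has length at most $n$ and no $p$-chain, then $\log\alpha(w)\le6(\log n)^{1-1/(p-1)}$.
\end{lemma}
\begin{proof}
We may assume that $T=\alpha(w)\ge2$. Let $A=2\log n/\log T\ge2$. A \emph{piece} is a nonempty restriction of a factor of $w$. Pieces have no $p$-chain, and nonempty factors and restrictions of pieces are pieces. Choose a piece $u$ maximizing $\alpha(u)^A/|u|$, and let $S=\alpha(u)$. Comparing $u$ with $w$ gives $S^A\ge T^A/n=T^{A/2}$, so $S\ge\sqrt T$. Moreover,
\begin{equation}\label{eq:piece}
|v|\ge|u|\,(\alpha(v)/S)^A\qquad\text{for every piece }v.
\end{equation}

\begin{claim}
We have $S<2\cdot4^{(A+3)^{p-2}}$.
\end{claim}
\begin{claimproof}
Suppose not. We construct pieces $v_1=u,v_2,\dots,v_p$ such that the numbers $s_i=\alpha(v_i)$ and $x_i=4S/s_i$ satisfy $4\le x_i\le4^{(A+3)^{i-1}}$.

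Let $i<p$. Then $x_i\le S/2$, so $s_i\ge8$. Put $q=\lceil s_i/4\rceil$ and cut $v_i$ greedily, from the left, into longest possible \emph{blocks} with at most $q$ distinct letters. Every block but the last has exactly $q$ distinct letters, so by~\eqref{eq:piece} its length is at least $|u|/x_i^A$. Hence there are at most $2x_i^A$ blocks.

Call a block \emph{late} if more than $q$ distinct letters occur before it in $v_i$. The other blocks contain at most $2q\le3s_i/4$ distinct letters in total. So some late block $b_i$ contains the first occurrences in $v_i$ of at least $s_i/(8x_i^A)$ letters. Let $v_{i+1}$ be the restriction of $b_i$ to these letters. Then $x_{i+1}\le8x_i^{A+1}\le x_i^{A+3}$, as required. Since $b_i$ is late, some letter $a_i$ of $v_i$ occurs before $b_i$ but not in $b_i$. Finally, let $a_p$ be any letter of $v_p$.

Let $J_i$ be the interval of positions of $u$ spanned by $b_i$, so that $J_1\supseteq\dots\supseteq J_{p-1}$. By induction, the letters of $v_{i+1}$ do not occur in $u$ before $J_i$, and $v_{i+1}$ consists of all their occurrences in $J_i$. Consequently, $a_i$ occurs before $J_i$ but not in $J_i$, while $a_{i+1}$ does not occur before $J_i$. The prefix of $u$ ending with the first occurrence of $a_p$ ends inside every $J_i$. Hence $a_1,\dots,a_p$ are sorted in this prefix, a contradiction.
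\end{claimproof}

It follows that $\log T\le2+4(A+3)^{p-2}\le6(3A)^{p-2}=6(6\log n/\log T)^{p-2}$, which rearranges to the desired bound.
\end{proof}

\subsection{... can have many letters}
A \emph{$T$-walk} is a walk from $0$ to $T$ in the path with vertices $0,1,\dots,T$. We name the edge $\{e-1,e\}$ by the letter $e\in[T]$ and identify a walk with its sequence of edges. A walk is \emph{$p$-crooked} if it has no $p$-chain. The name is borrowed from the crooked chains that define the pseudo-arc~\cite{Bing}. Paths zigzagging along a sequence of vertices also appear in the work of Chudnovsky, Hajebi, and Spirkl~\cite{CHS}. What matters for us is the trade-off between $p$ and the length of the walk.

Every chain in a walk is monotone. Indeed, if $a,b,c$ are sorted in a factor, then the walk gets from $a$ to $b$ avoiding $c$, and from $b$ to $c$ avoiding $a$, so $b$ lies between $a$ and $c$. Thus, if $w$ is not $p$-crooked, then some letters $e_1<\dots<e_p$ are sorted in a factor of $w$ or $\bar w$. We call a shortest such factor a \emph{witness}. It starts with $e_1$, ends with $e_p$, and uses neither of them elsewhere. So its inner vertices lie in the interval $[e_1,e_p-1]$.

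\begin{lemma}\label{lem:product}
Let $p\ge5$. From a $p$-crooked $T$-walk $w$ and a $(p-2)$-crooked $C$-walk $o$, one can construct a $p$-crooked $CT$-walk of length at most $(4T+1)\,|w|\,|o|$.
\end{lemma}
\begin{proof}
For $b\in[T]$, let $x_b$ be the prefix of $w$ up to the first visit to the vertex $b$, and let $y_b$ be the suffix of $w$ from the last visit to the vertex $b-1$. The letters of $x_b$ are exactly $1,\dots,b$, and those of $y_b$ are exactly $b,\dots,T$. Consider the $T$-walk
\[s=x_1\bar x_1\,x_2\bar x_2\cdots x_T\bar x_T\ \ w\ \ \bar y_1y_1\,\bar y_2y_2\cdots\bar y_Ty_T,\]
whose length is at most $(4T+1)|w|$.

\begin{claim}\label{clm:shield}
The walk $s$ is $p$-crooked. No two letters are sorted in $s$, and no three letters are sorted in a prefix or a suffix of $s$.
\end{claim}
\begin{claimproof}
A witness has neither $0$ nor $T$ as an inner vertex. So, up to reversal, it lies in $w$, in some $x_b\bar x_b$, or in some $\bar y_by_b$. In the second case $e_p\le b$, so the turning point $b$ is not an inner vertex. In the third case $e_1\ge b$, so the turning point $b-1$ is not an inner vertex. Hence the witness is a factor of $w$ or $\bar w$, which is impossible.

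No two letters are sorted in $s$, as both $x_T$ and $\bar x_T$ contain all letters. Let $a<b<c$. A prefix containing $c$ contains $x_b\bar x_b$, where $a$ and $b$ are not sorted in either order. A suffix containing $a$ contains $\bar y_by_b$, where the same holds for $b$ and $c$.
\end{claimproof}

Replace every step of $o$ along an edge $i$ by a copy of $s$ shifted by $(i-1)T$, reversed if the step goes down. This gives a $CT$-walk of the required length. The letters $(i-1)T+1,\dots,iT$ form \emph{zone} $i$.

Suppose the new walk has a witness for $e_1<\dots<e_p$; call these letters \emph{chosen}. If they lie in one zone, then no inner vertex of the witness is a multiple of $T$. So the witness lies in a single copy of $s$, contradicting Claim~\ref{clm:shield}.

Otherwise the witness consists of a nonempty suffix of a copy of $s$ or $\bar s$, some full copies, and a nonempty prefix of a copy. Let $i$ be the zone of $e_1$. The first part ends at an inner vertex of the witness, hence at $iT$. So it contains all chosen letters of zone $i$, and by Claim~\ref{clm:shield} there are at most two of them. The same holds for the zone of $e_p$. Each zone in between is crossed by a full copy, so it has at most one chosen letter.

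Thus at least $p-2$ zones have a chosen letter. Every part of the witness that lies in such a zone contains a chosen letter. Therefore these zones are sorted in a factor of $o$ or $\bar o$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:walks}
For all integers $j\ge0$ and $\mu\ge1$ there is a $(2j+3)$-crooked $2^{\mu^j}$-walk of length at most $2^{(4j+1)\mu^{j+1}}$. It can be computed in time polynomial in this bound.
\end{lemma}
\begin{proof}
For $j=0$, take the 2-walk with two steps. For $j\ge1$, let $o$ be the walk obtained for $j-1$. Start with the one-step 1-walk and apply Lemma~\ref{lem:product} $\mu$ times, always with the same $o$. Each application multiplies $T$ by $2^{\mu^{j-1}}$. As $4T+1\le2^{4\mu^j}$ throughout, it multiplies the length by at most $2^{4\mu^j}\cdot2^{(4j-3)\mu^j}$.
\end{proof}

\section{Families of hard instances}\label{sec:hard}
Let $w=w_1w_2\cdots$ be a $T$-walk. Consider a graph whose vertex set is partitioned into \emph{columns} $V_1,\dots,V_T$, each split into two \emph{sides}. Suppose it has pairwise disjoint cliques $Q_{r,t}\subseteq V_{w_t}$, called \emph{cells}, where $r$ ranges over a set of \emph{rows} and $t\in[|w|]$. Any of these sets may be empty, and the cells need not cover all vertices. A \emph{row edge} is an edge inside some set $Q_{r,t}\cup Q_{r,t+1}$. The graph is a \emph{$w$-loom} if
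\begin{itemize}
\item all edges between the two sides of each column are present, and
\item every other edge is a row edge.
\end{itemize}
In a $w$-loom, the columns met by a connected set are consecutive.

For $w=1\,2\cdots T$, this definition includes the \emph{loom grids} of~\cite{BC,CMPR}. From these papers we take the idea that a cycle forces an edge dominating a whole column.

\begin{lemma}\label{lem:exclude}
Let $p\ge3$ and $k=5(p+2)$. If $w$ is $p$-crooked, then every $w$-loom excludes $\Gamma_{3,k}$ and $D_{2,k}$ as induced minors.
\end{lemma}
\begin{proof}
Suppose a $w$-loom contains a model of one of these graphs, where we view $D_{2,k}$ as a spanning subgraph of $\Gamma_{3,k}$. Delete all vertices outside the model. Split the grid into $p+2$ consecutive $3\times5$ panels, and let $U_g$ be the union of the branch sets of the $g$-th panel. Each $U_g$ is connected.

\begin{claim}
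For each $g$ there is a column index $e_g$ such that $\emptyset\neq V_{e_g}\subseteq U_g$. The sequence $e_1,\dots,e_{p+2}$ is strictly monotone.
\end{claim}
\begin{claimproof}
The boundary of the central $3\times3$ part of the panel is an induced 8-cycle. So the union of its branch sets contains an induced cycle of length at least 8. An induced cycle made of row edges lies in one row. As it has no clique cutset, it meets at most two cells, and so it has length at most 4. Hence our cycle has an edge $uv$ joining the two sides of some column $V_{e_g}$. Every vertex of this column is adjacent to $u$ or $v$, and all neighbors of $u$ and $v$ lie in $U_g$.

Let $f<g<h$. The connected set $U_f\cup\dots\cup U_g$ contains $V_{e_f}$ and $V_{e_g}$ and avoids $V_{e_h}$. So $e_h$ is not between $e_f$ and $e_g$. Symmetrically, $e_f$ is not between $e_g$ and $e_h$. Thus $e_g$ is between $e_f$ and $e_h$.
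\end{claimproof}

Let $J$ be the interval of column indices with ends $e_2$ and $e_{p+1}$. Since $U_1$ avoids $V_{e_2}$ and $U_{p+2}$ avoids $V_{e_{p+1}}$, these two sets lie on opposite sides of $J$. Let $R$ and $R'$ be the unions of the branch sets of the top and the bottom row of the grid. They are connected and anticomplete, and $R'$ meets every column in $J$. Therefore $R$ does not meet both sides of any column in $J$.

Among the $U_1$-$U_{p+2}$-paths in $R$ along which the panel index never decreases, take a shortest one. It is induced and meets every column in $J$. Its vertices in $V_{e_g}$ precede those in $V_{e_{g+1}}$, for each $g$. Let $P$ be its subpath from the last vertex in $V_{e_2}$ to the first vertex in $V_{e_{p+1}}$.

The path $P$ stays in the columns from $J$, so it uses only row edges. As $P$ is induced and cells are cliques, it never returns to a cell that it has left. Thus $P$ runs in one direction through consecutive cells of one row. It follows that $e_2,\dots,e_{p+1}$ are sorted in a factor of $w$ or $\bar w$, a contradiction.
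\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let the variables be $1,\dots,N$. Lemma~\ref{lem:walks} with $\mu=\lceil(\log2N)^{1/j}\rceil$ gives a $(2j+3)$-crooked $T$-walk $w$ with $T\ge2N$ and $\log|w|=\Oh((\log N)^{1+1/j})$. For each problem we build an equivalent instance on a $w$-loom with $\Oh(N^3|w|)$ vertices and one row per clause. By Lemma~\ref{lem:exclude}, this proves the theorem.

\medskip\noindent\textbf{Independent sets.}
The cell $Q_{r,t}$ has a vertex for every pair $(x,\sigma)\in\{0,1\}^2$, placed on side $x$ of its column. The \emph{input} of this vertex is $\sigma$. Its \emph{output} is 1 if $\sigma=1$, or if $w_t\le N$ and giving the value $x$ to the variable $w_t$ satisfies clause $r$. Otherwise its output is 0. In the first cell of each row we keep only the vertices with input 0, and in the last cell only those with output 1. Besides the edges inside cells and between sides, we join $u\in Q_{r,t}$ to $v\in Q_{r,t+1}$ whenever the output of $u$ differs from the input of $v$.

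An independent set with a vertex in every cell uses one side of each column, so it defines an assignment. In every row, one of its vertices has input 0 and output 1, so the assignment satisfies every clause. Conversely, given a satisfying assignment, extend it arbitrarily to $[T]$. In each cell, pick the vertex with the assigned value whose input records whether an earlier cell of the row has satisfied the clause. As all letters occur in $w$, this vertex exists also in the last cell. So the formula is satisfiable if and only if the independence number equals the number of cells.

\medskip\noindent\textbf{List colorings.}
For $i\in[N]$, one side of column $2i-1$ is a single vertex $h_i$ with list $\{1,2\}$, whose color encodes the value of variable $i$. In each other column one side is empty. All cells lie on the remaining sides.

Each row is a path through its cells. By default, a cell is a \emph{pair} of consecutive vertices. Both have list $\{1,2,3\}$ if the column contains some $h_i$, and list $\{1,3\}$ otherwise. For each literal of the clause, say on variable $i$, choose $t$ with $w_t=2i-1$ and $w_{t+1}=2i$. These two cells get only one vertex each, and together they form a pair. Their lists are $\{1,2,3\}$ and $\{c,3\}$, respectively, where $c$ is the color of $h_i$ that makes the literal true. Let $z_1,\dots,z_{2a}$ be the resulting path. We remove color 3 from the lists of $z_1$ and $z_{2a}$.

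Once all $h_i$ are colored, each vertex of the path has exactly one available color other than 3. In a pair, these two colors differ exactly when the pair belongs to a true literal. If there is no such pair, then $z_2,z_4,\dots,z_{2a}$ are forced in turn to get color 3, which is impossible. If $z_{2b-1}z_{2b}$ is such a pair, give color 3 to $z_2,z_4,\dots,z_{2b-2}$ and to $z_{2b+1},z_{2b+3},\dots,z_{2a-1}$. Give each remaining vertex its available color other than 3. Hence the graph has a list coloring if and only if the formula is satisfiable.
\end{proof}

\section{Excluding a grid and a Pohoata--Davies graph}\label{sec:structure}
In this section and the next one we fix $m\ge3$ and $k\ge4$, and hidden constants may depend on them. Let $\cC$ be the class of graphs that exclude $H=\Gamma_{m,k}$ and $D_{m,k}$ as induced minors. All graphs from $\cC$ that we consider have at most $n$ vertices, where $n\ge4$. We set
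\[p=2k-1,\qquad \eps=\frac1{p-1}\le\frac16,\qquad T=\Big\lfloor2^{6(\log n)^{1-\eps}}\Big\rfloor+1.\]

\subsection{Balanced separators made of balls}
For classes that also exclude a biclique, separators of this kind were obtained in~\cite{coarse}. We can afford a large radius, which allows a short proof based on the random partitions of Miller, Peng, Vladu, and Xu~\cite{MPVX}.

\begin{lemma}\label{lem:separator}
There is an integer $q=2^{\Oh((\log n)^{5/6})}$ such that every $G\in\cC$ has at most $q$ balls of radius $q$ whose removal leaves components with at most $|V(G)|/2$ vertices.
\end{lemma}
\begin{proof}
Let $j=\lceil(\log n)^{1/6}\rceil$ and $\beta=\frac12(4n)^{-1/j}$. Give each vertex $x$ an independent exponential random variable $\xi_x$ of rate $\beta$. Put each vertex $v$ into the \emph{cluster} of the vertex $x$ that maximizes $\xi_x-\dist(x,v)$. This cluster then contains all shortest $x$-$v$-paths, and $\dist(x,v)\le\xi_x$. With probability at least $3/4$, all $\xi_x$ are at most $\beta^{-1}\ln(4n)=2^{\Oh((\log n)^{5/6})}$.

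Fix $v$ and consider the values $\xi_x-\dist(x,v)$. If $N[v]$ meets the cluster of $x$, then the value of $x$ is within 2 of the largest one. So if $N[v]$ meets more than $j$ clusters, then each of the $j$ largest values exceeds the $(j+1)$-st by at most 2. Condition on which vertices have the $j$ largest values, and on all the other values. By memorylessness, this event has probability at most $(1-e^{-2\beta})^j\le1/(4n)$. Hence we can fix an outcome in which the bound on all $\xi_x$ holds and every closed neighborhood meets at most $j$ clusters.

Let $Q$ be obtained by contracting the clusters, and let $Q'$ be its subcubic subgraph given by Theorem~\ref{thm:CC}. For each edge of $Q'$, choose a corresponding edge of $G$ and join its ends to the centers of their clusters by shortest paths. Let $F$ be induced by all these paths and centers. Then $Q'$ is a minor of $F$. Each cluster contains at most three of the paths, and a vertex has at most three neighbors on a shortest path. So $F$ has maximum degree at most $9j$.

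By Theorem~\ref{thm:Kor}, the treewidth of $F$, and hence that of $Q'$ and of $Q$, is $2^{\Oh(j^5)}$. Weighting clusters by their sizes, we find $2^{\Oh(j^5)}$ clusters whose removal leaves components with at most $|V(G)|/2$ vertices. Each of them lies in a ball of the required radius.
\end{proof}

\subsection{Paths that touch many connected sets}

\begin{lemma}\label{lem:rich}
Let $G\in\cC$, let $\cB$ be a family of pairwise anticomplete connected sets in $G$, and let $\cP$ be a family of pairwise anticomplete induced paths. Suppose that each path of $\cP$ touches at least $T$ members of $\cB$, but none of its vertices or edges touches two members. Then $|\cP|=\Oh(T^{p-1}|\cB|)$.
\end{lemma}
\begin{proof}
Shorten the paths so that each touches exactly $T$ members. Listing the members touched by consecutive vertices of a path gives a word of length at most $n$ with $T$ distinct letters. By Lemma~\ref{lem:few} it has a $p$-chain; fix one for each path. The lemma follows from the next two claims.

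\begin{claim}
There are $\Oh(T^{p-1}|\cB|)$ distinct chains.
\end{claim}
\begin{claimproof}
We use the sampling argument of Clarkson and Shor~\cite{CS}. Let $F$ be the graph on $\cB$ in which two members are adjacent if some path touches both, and fix one such path for each edge. Consider any $\cB'\subseteq\cB$ and sample its members independently with probability $1/T$. Keep an edge of $F[\cB']$ if its ends are exactly the sampled members touched by its path. This has probability at least $T^{-2}(1-1/T)^{T-2}\ge1/(3T^2)$.

Distinct kept edges have distinct paths. By Observation~\ref{obs:model}, the sampled members and the kept edges form an $H$-minor-free graph. Taking expectations gives $|E(F[\cB'])|/(3T^2)=\Oh(|\cB'|/T)$. So $F$ is $\Oh(T)$-degenerate, and it has $\Oh(T^{p-1}|\cB|)$ cliques of size $p$. Every chain is an ordering of such a clique.
\end{claimproof}

\begin{claim}
Fewer than $m^{3^p}$ paths have the same chain.
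\end{claim}
\begin{claimproof}
Suppose that paths $P_r$, for $r\in I=[m^{3^p}]$, have the chain $B_1,\dots,B_p$. Shorten them so that these letters are sorted. Let $P_{r,i}$ be the shortest subpath of $P_r$ containing all its vertices that touch $B_i$. The subpaths $P_{r,1},\dots,P_{r,p}$ are disjoint and appear in this order. They are pairwise anticomplete, since $P_r$ is induced and none of its edges touches two members of $\cB$. Hence the sets $Z_i=B_i\cup\bigcup_rP_{r,i}$ are pairwise anticomplete.

For $i=1,\dots,p$ in turn, we shrink $I$ from its current size $a^3$ to size $a$. Take the connected graph induced by $B_i\cup\bigcup_{r\in I}P_{r,i}$ and contract each $P_{r,i}$ to a \emph{terminal} $z_r$. Take a BFS tree rooted at a terminal, and prune it until all leaves are terminals. There are two cases.
\begin{enumerate}[(a)]
\item The tree has at least $a$ leaves other than the root. We keep the indices of $a$ such leaves. The rest of the tree is connected and adjacent to each of them.
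\item Otherwise some root-to-leaf path, which is induced, contains at least $a^2$ terminals. By the Erd\H{o}s--Szekeres theorem, $a$ of them appear in monotone order of indices. We keep these indices.
\end{enumerate}

At the end $|I|=m$. Choose $k$ of the $2k-1$ steps in which the same case occurred. For each chosen step $i$, its \emph{connector} consists of the vertices of $G$ that correspond to the rest of the tree in case (a), or to the path without the terminals of the final set $I$ in case (b). The connector lies in $Z_i$. For $r\in I$, it is disjoint from $P_r$, and its neighbors on $P_r$ lie in $P_{r,i}$.

Contract each $P_r$ with $r\in I$ to a $k$-vertex path, each of whose vertices contains one chosen subpath $P_{r,i}$. In case (a), contracting the connectors gives $D_{m,k}$ as an induced minor. In case (b), we keep only the parts of the connectors between consecutive terminals and contract them to edges, which gives $\Gamma_{m,k}$. Both outcomes contradict $G\in\cC$.
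\end{claimproof}
This completes the proof.
\end{proof}

\section{Branching depth}\label{sec:branching}
We treat both problems at once. Let $\theta=1$ for \MWIS and $\theta=2$ for \LCol. An \emph{instance} is a graph from $\cC$ in which every vertex $v$ has a list $L(v)\subseteq[2\theta-1]$ of size at least $\theta$. Note that any two lists intersect. For $\theta=1$ the lists carry no information. Weights are irrelevant to the analysis. A \emph{subinstance} is an instance obtained by deleting vertices and shrinking lists.

An \emph{option} of $G$ is a pair $(v,c)$ with $c\in L(v)$. The subinstance $G/(v,c)$ is obtained by deleting $v$, removing $c$ from the lists of its neighbors, and deleting the vertices whose lists became too short. For $\theta=1$ it is $G-N[v]$.

The \emph{depth} of the empty instance is 0. For nonempty $G$ it is
\[\rho(G)=1+\max_C\ \min_{(v,c)}\ \rho\big(C/(v,c)\big),\]
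where $C$ ranges over the nonempty connected subinstances of $G$, and $(v,c)$ over the options of $C$. A subinstance $C$ attaining the maximum is a \emph{core} of $G$; the empty instance is its own core. The definition gives the following properties.
\begin{enumerate}[(D1)]
\item Passing to a subinstance does not increase depth.
\item If $G$ is nonempty and connected, then $\rho(G/(v,c))\le\rho(G)-1$ for some option $(v,c)$.
\item If $C$ is a core of $G$, then $\rho(C)=\rho(G)$, and $\rho(C/(v,c))\ge\rho(G)-1$ for every option of $C$.
\end{enumerate}

\subsection{The algorithm}
The following procedure is modeled on the construction of low-rank decision trees by Ehrenfeucht and Haussler~\cite{EH}.

\begin{lemma}\label{lem:algorithm}
An instance $G$ can be solved in time $n^{\Oh(\rho(G)+1)}$.
\end{lemma}
\begin{proof}
An option $(v,c)$ splits the problem into two cases. In the \emph{positive} case $v$ joins the independent set, or gets color $c$. In the \emph{negative} case $v$ is deleted, or loses color $c$. For \LCol we then exhaustively color and delete vertices with one-element lists, updating the lists of their neighbors. If a list becomes empty, the case is settled. Otherwise, in both problems, the positive case leaves a subinstance of $G/(v,c)$, and the negative case leaves a subinstance of $G$ without the option $(v,c)$.

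We define a procedure with a parameter $r$ that either solves its input or gives up. It solves the empty instance directly, and otherwise it gives up if $r=0$. On a disconnected instance it calls itself on each component, with parameter $r$. On a connected instance it tries the positive case of every option, with parameter $r-1$. As soon as one of them is solved, it turns to the negative case of the same option, with parameter $r$. It gives up if no positive case is solved, or if a call with parameter $r$ gives up.

All returned answers are correct. By (D1), (D2), and induction, the procedure does not give up if $\rho(G)\le r$. Along the calls that keep the parameter $r$, each negative case discards an option for good, and distinct components have disjoint options. So there are $\Oh(n)$ such calls, and each makes at most $3n$ calls with parameter $r-1$. It remains to try $r=0,1,2,\dots$ in turn.
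\end{proof}

\subsection{Two ways to simplify an instance}
We say that we can \emph{reach} a subinstance $G'$ of $G$ \emph{at cost} $b$ if $\rho(G')\ge\rho(G)-b$. Costs of consecutive moves add up.

\begin{lemma}\label{lem:halve}
Let $W\subseteq V(G)$. At cost $\rho(G[W])$ we can reach a subinstance in which the remaining vertices of $W$ induce components with at most $|W|/2$ vertices.
\end{lemma}
\begin{proof}
Pass to a core $C$. If the vertices of $W$ in $C$ induce a component $D$ with more than $|W|/2$ vertices, take an option $(v,c)$ of $D$ given by (D2), pass to $C/(v,c)$, and repeat. By (D3), each repetition costs 1. The next large component, if there is one, intersects $D$, so it is a subinstance of $D/(v,c)$. Thus its depth is smaller than that of $D$, and there are at most $\rho(G[W])$ repetitions.
\end{proof}

The next proof combines the path-counting potential of Pilipczuk, Pilipczuk, and Rzążewski~\cite{PPR} with a random embedding, as used by Korhonen and Lokshtanov~\cite{KL}.

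\begin{lemma}\label{lem:spread}
Let $U\subseteq V(G)$ and $d\ge1$. At cost $\Oh(d^2\log n)$ we can reach a subinstance in which every ball of radius $d$ contains at most $|U|/2$ vertices of $U$.
\end{lemma}
\begin{proof}
A \emph{marked path} is a path with at most $2d+1$ vertices, together with an arbitrary choice of one list element for each of its vertices. Let $\pi(u,u')$ be the number of marked $u$-$u'$-paths in the current subinstance, and let
\[\Phi=\sum_{(u,u')\in U\times U}\ln\big(1+\pi(u,u')\big).\]
Then $0\le\Phi=\Oh(|U|^2d\log n)$, and passing to a subinstance does not increase $\Phi$. Pass to a core $C$, and suppose that a ball of radius $d$ in $C$ contains a set $U'\subseteq U$ with $|U'|>|U|/2$. By (D3), it suffices to find an option of $C$ that decreases $\Phi$ by $\Omega(|U|^2/d)$.

A \emph{random path} is obtained by choosing two ends in $U'$ independently and uniformly, and then a uniformly random marked path between them.

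\begin{claim}
Two independent random paths touch with probability at least $\gamma=(3|E(H)|)^{-2}$.
\end{claim}
\begin{claimproof}
Independently choose uniform vertices $u_a\in U'$ for $a\in V(H)$, and $u_{a,e}\in U'$ for $a\in e\in E(H)$. Then choose uniformly random marked paths $P_{a,e}$ from $u_a$ to $u_{a,e}$, and $P_e$ from $u_{a,e}$ to $u_{b,e}$ for $e=ab$. Any two of these $3|E(H)|$ paths whose ends have disjoint indices are independent random paths. If no such two touch, then the sets $Y_a=\bigcup_{e\ni a}V(P_{a,e})$ and $Y_e=V(P_e)$ contradict Observation~\ref{obs:model} with $F=H$. So some such two always touch, and the union bound gives the claim.
\end{claimproof}

Hence some vertex $v$ of $C$ is touched by a random path with probability at least $\gamma/(2d+1)$. Given the underlying path, its marks are independent and uniform. Choose $c\in L(v)$ uniformly. A path containing $v$ does not survive in $C/(v,c)$. A path containing a neighbor of $v$ has the mark $c$ on that neighbor with probability at least $1/9$, as the two lists intersect. So some option $(v,c)$ destroys a random path with probability $\Omega(1/d)$.

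If a fraction $\lambda$ of $\pi\ge1$ marked paths is destroyed, then $\ln(1+\pi)$ decreases by at least $\lambda\pi/(1+\pi)\ge\lambda/2$. Summing over the more than $|U|^2/4$ pairs in $U'\times U'$ gives the required decrease.
\end{proof}

\subsection{Bounding the depth}
Let $q$ be as in Lemma~\ref{lem:separator} and let $\ell=\lceil\log n\rceil$. For real $0\le x\le n$, let $R(x)$ be the largest depth of an instance with at most $x$ vertices.

We accumulate many separators, use them to find a small set that separates the graph, and recurse on that set. Layered families of separators and barriers play a similar role in~\cite{CCEL}. The point of the next lemma is that $Z$ does not depend on $K$.

\begin{lemma}\label{lem:recursion}
There is $Z=2^{\Oh((\log n)^{1-\eps})}$ such that, for every integer $K\ge2$ and all $x\le n$,
\[R(x)\le R(0.9x)+Z\cdot\big(K+R(x/K)\big).\]
\end{lemma}
\begin{proof}
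We may assume that $x\ge2$. Let $G$ be an instance with at most $x$ vertices, and set
\[s=2q+3,\qquad\kappa=q(\ell+1),\qquad\Lambda=\kappa(T+2),\qquad\Delta=4K\Lambda,\qquad N=50\ell\Delta.\]

\medskip\noindent\textbf{Step 1. Collecting separators.}
We perform $N$ rounds, starting from $G_1=G$. In round $i$, apply Lemma~\ref{lem:separator} to $G_i$. We call the resulting balls the \emph{hubs} of this round and give them distinct numbers from $[q]$. Hubs from different rounds are regarded as distinct.

The \emph{level} of a hub $B_{G_i}(y,q)$ is the largest integer $h\ge0$ with $|B_{G_i}(y,hs)|\ge2^h$. Thus $h\le\ell$, and the set $U=B_{G_i}(y,(h+1)s)$ has fewer than $2^{h+1}$ vertices. For each hub of the round in turn, apply Lemma~\ref{lem:spread} with $d=s\ell$ to what remains of its set $U$. Let $G_{i+1}$ be the result.

Let $G'$ be a core of $G_{N+1}$. We have reached it at cost $\Oh(Nqs^2\ell^3)$. The \emph{type} of a hub consists of its number and its level, so there are at most $\kappa$ types.

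\begin{claim}\label{clm:types}
Hubs of the same type are pairwise anticomplete, and no vertex or edge of $G'$ touches two of them.
\end{claim}
\begin{claimproof}
Otherwise two hubs $B_{G_i}(y,q)$ and $B_{G_j}(y',q)$ with $i<j$ and the same level $h$ are at distance at most 3 in $G_i$. Then $\dist_{G_i}(y,y')\le s$, so $B_{G_j}(y',hs)$ is contained in the set $U$ of the first hub. By the choice of $G_{i+1}$, this ball has at most $|U|/2<2^h$ vertices. This contradicts the level of the second hub.
\end{claimproof}

If $G'$ has at most $0.9x$ vertices, then $\rho(G')\le R(0.9x)$ and inequality~\eqref{eq:total} below already holds. So assume that it has more.

\medskip\noindent\textbf{Step 2. Finding a small window.}
For distinct $u,v\in V(G')$, let $\delta(u,v)$ be the least number of hubs touched by a $u$-$v$-path in $G'$, and let $\delta(u,u)=0$. Then $\delta$ satisfies the triangle inequality. By Claim~\ref{clm:types}, we have $\delta(u,v)\le\kappa$ for every edge $uv$.

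\begin{claim}
There are sets $A,A'\subseteq V(G')$, each of size at least $0.1x$, such that $\delta(u,v)>\Delta$ for all $u\in A$ and $v\in A'$.
\end{claim}
\begin{claimproof}
Fix $u$. The hubs of any one round leave components with at most $x/2$ vertices. So for all but at most $x/2$ vertices $v$, we have $v\ne u$ and every $u$-$v$-path in $G'$ touches a hub of that round. Hence every set $S\subseteq V(G')$ of size at least $0.6x$ satisfies
\begin{equation}\label{eq:far}
\sum_{v\in S}\delta(u,v)\ge N(|S|-x/2)\ge N|S|/6.
\end{equation}

We now use region growing~\cite{LR}. Pick a vertex $u$ that has not been removed yet, and let $S_t$ be the set of such vertices $v$ with $\delta(u,v)\le t\Delta$. Take the least integer $t\ge0$ with $|S_{t+1}|\le1.1|S_t|$; note that $t\le8\ell$. Record $S_t$, remove $S_{t+1}$, and repeat until nothing is left. The function $\delta$ is not changed by the removals.

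The recorded sets are at $\delta$-distance more than $\Delta$ from each other, and their total size is at least $0.9x/1.1>0.8x$. As $8\ell\Delta<N/6$, each has fewer than $0.6x$ vertices by~\eqref{eq:far}. Add them to $A$ one by one until $|A|\ge0.1x$. Then $|A|<0.7x$, and the other recorded sets form $A'$.
\end{claimproof}

Let $\varphi(v)=\min_{u\in A}\delta(u,v)$. This function is 0 on $A$, exceeds $\Delta$ on $A'$, and changes by at most $\kappa$ along an edge. Hence the \emph{windows}
\[W_i=\{v\in V(G') : (2i-1)\Lambda<\varphi(v)\le2i\Lambda\},\qquad i\in[2K],\]
are pairwise anticomplete. Call an induced path in $G'$ \emph{rich} if it touches at least $T$ hubs of one type.

\begin{claim}\label{clm:cross}
Every induced $A$-$A'$-path in $G'$ has a rich subpath inside each window.
\end{claim}
\begin{claimproof}
Take the first vertex with $\varphi>2i\Lambda$, and the last vertex before it with $\varphi\le(2i-1)\Lambda$. The subpath strictly between them lies in $W_i$. The values of $\varphi$ at its ends differ by at least $\Lambda-2\kappa=\kappa T$. So it touches at least $\kappa T$ hubs, and at least $T$ of them have the same type.
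\end{claimproof}

There are at most $qN$ hubs. By Claim~\ref{clm:types}, Lemma~\ref{lem:rich} applies to each type separately. So a family of pairwise anticomplete rich paths has $\Oh(T^{p-1}qN)$ members. As $N=200\ell K\Lambda$, we can write this bound as $KM$, where $M=\Oh(T^{p-1}q\ell\Lambda)$ does not depend on $K$.

Fewer than $K$ windows contain more than $M$ pairwise anticomplete rich paths, and fewer than $K$ windows have more than $x/K$ vertices. Fix a window $W$ of neither kind.

\medskip\noindent\textbf{Step 3. Cutting the window.}
In a subinstance of $G'$, consider the components induced by the remaining vertices of $W$. Call such a component \emph{active} if it contains a rich path. There are at most $M$ active components, each of depth at most $R(x/K)$. Apply Lemma~\ref{lem:halve} to each of them in turn. Every new active component lies in an old one, so the largest size of an active component is at least halved.

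After $\ell+1$ repetitions we reach a subinstance $G''$ with no active component, at cost $(\ell+1)M\cdot R(x/K)$. By Claim~\ref{clm:cross}, $G''$ has no $A$-$A'$-path. So a core of $G''$ avoids $A$ or $A'$, and thus has at most $0.9x$ vertices. Adding up the costs, we obtain
\begin{equation}\label{eq:total}
\rho(G)\le R(0.9x)+\Oh(Nqs^2\ell^3)+(\ell+1)M\cdot R(x/K).
\end{equation}
The lemma follows with $Z=(qT\ell)^{\Oh(1)}$, which is $2^{\Oh((\log n)^{1-\eps})}$ because $\eps\le1/6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The function $R$ is nondecreasing and vanishes below 1. Applying Lemma~\ref{lem:recursion} $8\ell$ times gives $R(x)\le8\ell Z\,(K+R(x/K))$, and so $K+R(x)\le9\ell Z\,(K+R(x/K))$. Therefore
\[R(n)\le K\cdot(9\ell Z)^{1+\log n/\log K}.\]
For $K=\big\lceil2^{(\log n)^{1-\eps/2}}\big\rceil$ we get $\log R(n)=\Oh((\log n)^{1-\eps/2})$.

An input of \MWIS is an instance. An input of \LCol becomes one, or is rejected, after eliminating the lists of size at most one. Lemma~\ref{lem:algorithm} solves it in time $n^{\Oh(R(n))}$. This is $\Oh(E_{1/(4k)}(n))$, since $\eps/2=1/(4k-4)>1/(4k)$.
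\end{proof}

\section{Complexity consequences}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In $D_{3,k}$, contract each of the $k$ further vertices with its neighbor on the third path. The result is $\Gamma_{3,k}$. So graphs in $\cG_k$ also exclude $D_{3,k}$, and the first item follows from Theorem~\ref{thm:upper}.

For the second item, let $j=\lfloor(k-25)/10\rfloor\ge1$. Theorem~\ref{thm:lower} produces $n$-vertex graphs in $\cG_{10j+25}\subseteq\cG_k$ with $\log n=\Oh((\log N)^{1+1/j})$. As $k\le10j+34\le22(j+1)$, we have $23/k>1/(j+1)$, and so $(1+1/j)(1-23/k)<1$. Thus $E_{23/k}(n)=2^{N^{o(1)}}$, and an algorithm with this running time would contradict ETH.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hierarchy}]
The lower bound in Theorem~\ref{thm:main} rules out quasipolynomial time. A polynomial-time reduction from \textsc{3-Sat}, combined with the upper bound, would solve \textsc{3-Sat} in time $2^{N^{o(1)}}$.

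A polynomial-time Turing reduction from $\Pi$ on $\cG_{100k}$ to $\Pi$ on $\cG_k$ would solve the former problem in time $\Oh(n^c\,E_{1/(4k)}(n^c))$ for some constant $c$. As $23/100<1/4$, this is $\Oh(E_{23/(100k)}(n))$, contradicting the lower bound for $100k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:others}]
Every planar graph is an induced minor of a sufficiently large grid. So, for some $m$ and $k$, every $H$-induced-minor-free graph excludes both $\Gamma_{m,k}$ and $D_{m,k}$. Theorem~\ref{thm:upper} gives running time $2^{n^{o(1)}}$, which rules out NP-hardness as above. The graphs produced by Theorem~\ref{thm:lower} for $j=1$ exclude $H$ and have quasipolynomial size. Hence a quasipolynomial algorithm would yield one for \textsc{3-Sat}.
\end{proof}

\section{Conclusion}\label{sec:outro}
We close with three open problems.

First, we have settled (Q3), but (Q1) and (Q2) remain open, and they now need separate answers. Our intermediate cases are NP-hard under quasipolynomial-time reductions. So it is still possible that, for every $H$, \MIS is either solvable in quasipolynomial time or hard in this weaker sense.

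Second, we did not optimize the constant 35. What is the smallest $k$ for which \MIS on $\cG_k$ has no quasipolynomial algorithm?

Finally, the two bounds on $\log f_p(n)$ have exponents $1-2/(p-1)$ and $1-1/(p-1)$. Determining the right one would be a first step towards the exact exponent in Theorem~\ref{thm:main}.

\end{document}
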